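\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage[left=3.25cm,right=3.25cm,top=2cm,bottom=2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pf}{\noindent\underline{\textbf{Proof:}} }

\title{\textbf{On Kummer rigidity for birational maps of surfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a birational map of a complex projective surface, of dynamical degree $\lambda>1$. Let $\mu$ be an absolutely continuous ergodic measure which integrates the logarithm of the distance to the indeterminacy points. We prove that $\mu$ has entropy $\Log\lambda$ only if $f$ is a Kummer example. In particular, the Green measure of Bedford and Diller is singular for every other birational map for which it is defined. This extends a theorem of Cantat and Dupont on automorphisms. The proof compares the slices of $\mu$ with the area in normal coordinates on the stable and unstable curves. It requires neither algebraic stability nor Green currents.
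\end{abstract}

\section{Introduction}

Let $X$ be a smooth complex projective surface, let $\omega$ be a K\"ahler form on $X$ and let $\vol:=\omega^2$. Let $f:X\dashrightarrow X$ be a birational map and let $I:=I(f)\cup I(f^{-1})$ be the set of indeterminacy points of $f$ and $f^{-1}$. We assume that the dynamical degree
$$\lambda:=\lim_{n\to+\infty}\Big(\int_X (f^n)^*\omega\wedge\omega\Big)^{1/n}$$
is larger than $1$. The entropy of $f$ is at most $\Log\lambda$, see \cite{DS}. For automorphisms, Cantat \cite{Can} obtained a measure of entropy $\Log\lambda$ as the intersection $\mu_f=T^+\wedge T^-$ of two Green currents. Bedford-Diller \cite{BD} defined $\mu_f$ for the algebraically stable birational maps which satisfy
\begin{equation}\label{eq:BD}
\sum_{n\geq0}\lambda^{-n}\,\big|\Log\dist\big(f^n(I(f^{-1})),I(f)\big)\big|<+\infty .
\end{equation}
Their Green measure $\mu=\mu_f$ is mixing and satisfies
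\begin{equation}\label{eq:int}
\Log\dist(\cdot,I)\in L^1(\mu).
\end{equation}
Dujardin \cite{Duj} proved that its entropy is $\Log\lambda$. We refer to \cite{dTV, LZ} for further work on measures of maximal entropy of meromorphic maps.\\

A classical problem is to decide when a measure of maximal entropy is absolutely continuous. For endomorphisms, this characterizes Latt\`es maps, by Zdunik \cite{Zd} on $\mathbb P^1$ and by Berteloot-Dupont \cite{BeDu} on $\mathbb P^k$. The invertible counterparts of Latt\`es maps are the following.

\begin{defn}\label{def:kummer}
The map $f$ is a Kummer example if there exist an abelian surface $\mathbb T$, a finite group $G$ of automorphisms of $\mathbb T$, an automorphism $A$ of $\mathbb T$ normalizing $G$ and a rational map $\pi:\mathbb T\dashrightarrow X$ such that $\pi$ induces a birational map $\mathbb T/G\dashrightarrow X$ and $f\circ\pi=\pi\circ A$.
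\end{defn}

\begin{thm}[Cantat-Dupont \cite{CD}]\label{thm:CD}
If $f$ is an automorphism and $\mu_f\ll\vol$, then $f$ is a Kummer example.
\end{thm}

Filip-Tosatti \cite{FT} gave another proof for K3 surfaces, which covers the non projective ones, and Jang \cite{Ja} treated automorphisms of projective hyperk\"ahler manifolds. To our knowledge, the problem has remained open for birational maps. The proofs just quoted use the absence of indeterminacy points. The one in \cite{CD} relies on the continuity of the potentials of $T^\pm$ to make the unstable curves a normal family, and the ones in \cite{FT,Ja} use Ricci-flat metrics. For a birational map, the potentials of $T^\pm$ have poles along the orbits of the indeterminacy points, and distinct stable curves meet there. Our main result solves the problem, without assuming \eqref{eq:BD} or algebraic stability.

\begin{thm}\label{thm:main}
Let $f$ be a birational map of a smooth complex projective surface with $\lambda>1$. Let $\mu\ll\vol$ be an ergodic invariant probability measure satisfying \eqref{eq:int}, and let $\chi_1\geq\chi_2$ be its Lyapunov exponents. Then $\chi_1\leq\frac12\Log\lambda$, and the following properties are equivalent.
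\begin{enumerate}
\item The entropy of $\mu$ is $\Log\lambda$.
\item $\chi_1=\frac12\Log\lambda$.
\item $f$ is a Kummer example and $\mu$ is the image by $\pi$ of the Haar measure of $\mathbb T$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Let $f$ be algebraically stable, with $\lambda>1$, and assume \eqref{eq:BD}. If $f$ is not a Kummer example, then $\mu_f$ is singular with respect to $\vol$. This is the case if $f$ is not birationally conjugate to an automorphism, if $\lambda$ is not an algebraic unit, or if $X=\mathbb P^2$.
\end{cor}

We do not use Theorem \ref{thm:CD}, so we also obtain a new proof of it.\\

Our starting point is an idea of Dupont-Tapiero \cite{DT} on endomorphisms of $\mathbb P^2$. They write an absolute continuity relation in normal coordinates and pull it back along recurrent inverse branches. The density tends to a constant, and the relation becomes an exact identity between the equilibrium measure and a slice of the Green current. We apply this to the slices of $\mu$ along the stable and unstable curves. When $\chi_1=\frac12\Log\lambda$, they are exactly the area measures of suitable parametrizations by $\C$, see Sections \ref{sec:norm} and \ref{sec:flat}. This is close to the description of conditional densities in \cite{LY} and to the first step of \cite{CD}.

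The exact identity allows us to compute averages along the curves, and these averages replace the normality used in \cite{CD}. We show in Section \ref{sec:size} that the stable curves of size less than $R$ occupy a proportion $o(R)$ of an unstable disc, along a sequence of scales. The other ones form a holomorphic motion, whose speed has a $\bar\partial$-derivative bounded by $1/R$. These two estimates just suffice to prove that the stable direction is holomorphic along unstable curves. We then treat all the jets of the stable curves and obtain two local holomorphic foliations, see Section \ref{sec:jets}. The torus is constructed in Section \ref{sec:proof}.

Let us mention the other ideas that we borrow. Holomorphic motions were used to prove that a stable lamination is holomorphic by Ghys \cite{Gh} and in \cite{CD}, for leaves of uniform size. Bounding the mass of the short leaves is a central tool of \cite{Duj}. The induction on jets is a holomorphic relative of Journ\'e's lemma \cite{Jo}.\\

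Our arguments use the absolute continuity along both families of curves. They do not answer the following question.

\begin{question}
Assume that $\mu$ is ergodic, satisfies \eqref{eq:int}, has entropy $\Log\lambda$ and that $\chi_1=\frac12\Log\lambda$, with no assumption of absolute continuity. Is $f$ a Kummer example?
\end{question}

\section{Classical results}

Until Section \ref{sec:proof} included, $f$ and $\mu$ are as in Theorem \ref{thm:main}, and we write $\mu=\psi\,\vol$. We set $x_n:=f^n(x)$, $\D(r):=\{|t|<r\}\subset\C$ and $\D:=\D(1)$. The words \emph{almost every} (a.e.) refer to $\mu$ for points of $X$, and to the Lebesgue measure $dt$ for points of $\C$ or $\C^2$.

\subsection{Lyapunov exponents}

We shall use the following standard consequence of Birkhoff's theorem.
\begin{itemize}
\item[$(\ast)$] If $g$ is a finite measurable function and $g\circ f-g$ is bounded above by an element of $L^1(\mu)$, then $g\circ f-g$ is integrable and has zero integral.
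\end{itemize}
Let $Z$ be the algebraic set of points at which $f$ or $f^{-1}$ is not a local biholomorphism. The first two derivatives of $f^{\pm1}$ are bounded by $C\dist(\cdot,I)^{-N}$ for some $C,N$. By \eqref{eq:int}, the exponents $\chi_1,\chi_2$ are thus well defined and $\Log|\Jac f^{\pm1}|\in L^1(\mu)$, where $\Jac$ is the complex Jacobian. The product $|\Jac f\cdot\Jac f^{-1}|$ is bounded by $C\dist(\cdot,Z)\dist(\cdot,I)^{-N}$ for other constants, hence
\begin{equation}\label{eq:intZ}
\Log\dist(\cdot,Z)\in L^1(\mu).
\end{equation}
In particular $\dist(x_n,Z)$ decreases subexponentially for almost every $x$. The invariance of $\mu$ reads
\begin{equation}\label{eq:psi}
\psi=(\psi\circ f)\,|\Jac f|^2 .
\end{equation}
Together with $(\ast)$, this gives $\chi_2=-\chi_1$. Ruelle's inequality, proved under \eqref{eq:intZ} by De Th\'elin \cite{dT}, then becomes
\begin{equation}\label{eq:ruelle}
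h_\mu(f)\leq 2\chi_1 .
\end{equation}
We assume from now on that $\chi_1>0$, since otherwise the first two items of Theorem \ref{thm:main} both fail. We denote by $E^u\oplus E^s$ the Oseledec splitting.

Finally, Diller-Favre \cite{DF} proved that $\int_X(f^n)^*\omega\wedge\omega=O(\lambda^{|n|})$ when $\lambda>1$. Therefore
\begin{equation}\label{eq:degree}
\forall n\in\mathbb Z\ ,\ \int_X\|df^n\|^2\,d\vol\leq C\lambda^{|n|}.
\end{equation}

\subsection{Normal forms for unstable curves}

Pesin's theory applies under \eqref{eq:intZ}, see \cite{dT,Duj}. The local unstable manifolds are holomorphic discs, and the dynamics along them can be linearized, see \cite{JV,BDM}. Pushing them forward by $f^n$ gives entire curves. The result states as follows.

\begin{thm}\label{thm:normal}
There exist an invariant Borel set $X_0\subset X\setminus Z$ of full measure and, for $x\in X_0$ and $v\in E^u(x)\setminus\{0\}$, a holomorphic map $\xi_v:\C\to X$ depending measurably on $v$, with the following properties.
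\begin{enumerate}
\item $\xi_v(0)=x$, $\xi_v'(0)=v$, $\xi_{cv}(t)=\xi_v(ct)$ and $f\circ\xi_v=\xi_{df(v)}$.
\item For $t$ in a compact set and $n$ large, $\dist(\xi_{df^{-n}(v)}(t),x_{-n})\leq e^{-n\chi_1/2}$.
\item Say that $t$ is \emph{regular} if $\xi_{df^{-n}(v)}(t)\notin Z$ for every $n\geq0$. The other parameters form a closed discrete subset of $\C\setminus\{0\}$, outside which $\xi_v$ is an injective immersion.
\item If $\xi_v(t)=\xi_{v'}(t')$ with $t$ and $t'$ regular, then $\xi_{v'}=\xi_v\circ h$ for an affine map $h$ sending $t'$ to $t$.
\end{enumerate}
\end{thm}

Item 4 is the usual affine structure of unstable manifolds, see \cite{BLS,CD}. At a regular parameter every $f^{-n}$ is a local biholomorphism, so the proof is the same as for automorphisms. Note that $t$ is regular as soon as $\xi_v(t)\in X_0$. We call the $\xi_v$ the \emph{unstable curves}. The \emph{stable curves} are the unstable curves of $f^{-1}$. We shall freely replace $X_0$ by smaller invariant sets of full measure.

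\subsection{Holomorphic motions}

A holomorphic motion of $K\subset\C$ over $\D(R)$ is a family of injections $\phi_w:K\to\C$, holomorphic in $w\in\D(R)$, such that $\phi_0$ is the identity.

\begin{thm}[\cite{BR,Sl}, see also \cite{AIM}]\label{thm:motion}
Such a motion extends to a holomorphic motion of $\C$ over $\D(R)$. The maps $\phi_w$ are then quasiconformal homeomorphisms, so that $\phi_w^{\pm1}$ preserve the sets of zero area. The speed $V:=\partial_w\phi_w|_{w=0}$ belongs to $W^{1,p}_{loc}$ for every finite $p$, it is differentiable almost everywhere, and $|\bar\partial V|\leq1/R$.
\end{thm}

A \emph{box} is a compact union of disjoint graphs $\{w=\eta_y(z)\}$, $y\in Y\subset\C$, in a chart $(z,w)$. We require that these graphs, called \emph{plaques}, lie over a common disc, satisfy $\eta_y(0)=y$ and are images of regular parameters by unstable curves. By Lusin's theorem and Item 4 of Theorem \ref{thm:normal}, countably many boxes cover a set of full measure. The plaques of a box form a holomorphic motion of $Y$. Hence $(z,y)\mapsto(z,\eta_y(z))$ sends null sets to null sets, and the conditional measures of $\mu$ on the plaques are absolutely continuous. Lebesgue's density theorem on the plaques now gives:

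\begin{lemme}\label{lem:approx}
Let $g$ be a measurable function on $X$. For almost every $x$ and every $v\in E^u(x)\setminus\{0\}$, the function $g\circ\xi_v$ has approximate limit $g(x)$ at $0$.
\end{lemme}

\section{Normalization of the Oseledec directions}\label{sec:norm}

We set $\alpha:=\sqrt\lambda$.

\begin{prop}\label{prop:norm}
We have $\chi_1\leq\Log\alpha$. If equality holds, there exist measurable nowhere vanishing sections $e^u$ of $E^u$ and $e^s$ of $E^s$, and functions $a,b$, such that
$$df(e^u(x))=a_x\,e^u(x_1)\ ,\quad df(e^s(x))=b_x\,e^s(x_1)\ ,\quad |a_x|=\alpha\ ,\quad |b_x|=\alpha^{-1}.$$
Moreover $|e^u|$ and $|e^s|$ belong to $L^2(\mu)$.
\end{prop}

\pf Let $g_n:=\lambda^{-n}\|df^n|_{E^u}\|^2$ on $X_0$, so that $g_{n+1}=g_1\cdot g_n\circ f$. For $\frac12\leq q<1$ we define $U_q:=\sum_{n\geq0}q^ng_n$ and $h_q:=(1-q)U_q$. By \eqref{eq:degree},
\begin{equation}\label{eq:hq}
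\int_{X_0}h_q\,d\vol\leq C .
\end{equation}
Since $\mu\ll\vol$, we get $1<U_q<+\infty$ almost everywhere. The relation $U_q=1+q\,g_1\cdot U_q\circ f$ can be written
$$\Log U_q\circ f-\Log U_q=\Log(1-1/U_q)-\Log q-\Log g_1 .$$
The right hand side is bounded above by an integrable function. Hence $(\ast)$ yields
$$0<\int\frac{d\mu}{U_q}\leq-\int\Log(1-1/U_q)\,d\mu=-\Log q-(2\chi_1-\Log\lambda).$$
Letting $q$ tend to $1$, we obtain $\chi_1\leq\Log\alpha$. If equality holds, we also obtain
\begin{equation}\label{eq:invhq}
\int\frac{d\mu}{h_q}\leq\frac{-\Log q}{1-q}\leq2 .
\end{equation}
By Koml\'os' theorem \cite{Ko}, a bounded sequence in $L^1$ has a subsequence whose Ces\`aro means converge almost everywhere to a finite limit. In view of \eqref{eq:hq}, there exists $q_j\to1$ such that the Ces\`aro means of $(h_{q_j})_j$ converge to a finite function $h$. The convexity of $t\mapsto1/t$, Fatou's lemma and \eqref{eq:invhq} give $\int h^{-1}d\mu\leq2$. The relation $h_q=(1-q)+q\,g_1\cdot h_q\circ f$ gives $h=g_1\cdot h\circ f$ in the limit. Any measurable section $e^u$ of $E^u$ with $|e^u|^2=1/h$ has the required properties. Since $\chi_2=-\chi_1$, the same argument for $f^{-1}$ provides $e^s$.\qed\\

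We assume until the end of Section \ref{sec:proof} that $\chi_1=\Log\alpha$. We denote by $\xi^u_x$ and $\xi^s_x$ the unstable and stable curves with derivatives $e^u(x)$ and $e^s(x)$ at $0$. They satisfy
\begin{equation}\label{eq:linear}
f\circ\xi^u_x(t)=\xi^u_{x_1}(a_xt)\ ,\qquad f\circ\xi^s_x(t)=\xi^s_{x_1}(b_xt).
\end{equation}
Let $\Theta:=|e^u\wedge e^s|$. We have $\Theta\circ f=|\Jac f|\,\Theta$. By \eqref{eq:psi} and ergodicity,
\begin{equation}\label{eq:theta}
\psi\,\Theta^2\ \textrm{ is almost everywhere equal to a positive constant.}
\end{equation}

\section{Slices of \texorpdfstring{$\mu$}{mu} in normal coordinates}\label{sec:flat}

The next lemma is the form in which we use the idea of \cite{DT}. Approximate limits take the place of the continuity of the density.

\begin{lemme}\label{lem:zoom}
Let $\kappa_x(t)$ be a measurable function on $X_0\times\C$ such that $\kappa_{x_1}(a_xt)=\kappa_x(t)$ almost everywhere. If $\kappa_x$ has approximate limit $1$ at $0$ for almost every $x$, then $\kappa=1$ almost everywhere.
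\end{lemme}

\pf Let $\Delta(x,r)$ be the average of $\min(1,|\kappa_x-1|)$ on $\D(r)$. We have $\Delta(x,r)=\Delta(x_{-n},\alpha^{-n}r)$. Hence $\int\Delta(\cdot,r)\,d\mu=\int\Delta(\cdot,\alpha^{-n}r)\,d\mu$, which tends to $0$ by dominated convergence.\qed

\begin{prop}\label{prop:flat}
The following properties hold, as well as their analogues for $\xi^s$.
\begin{enumerate}
\item For almost every $(x,t)$, the point $y=\xi^u_x(t)$ belongs to $X_0$ and $\xi^u_y(\cdot)=\xi^u_x(t+e^{i\theta}\,\cdot)$ for some real $\theta$. In particular $|(\xi^u_x)'(t)|=|e^u(y)|$.
\item For every measurable function $g\geq0$ and every $r>0$,
$$\int_X\int_{\D(r)}g(\xi^u_x(t))\,dt\,d\mu(x)=\pi r^2\int_X g\,d\mu .$$
In particular, if $\mu(N)=0$, then $(\xi^u_x)^{-1}(N)$ has zero area for almost every $x$.
\item For almost every $x$, the function $\Theta\circ\xi^u_x$ coincides almost everywhere near $0$ with a positive continuous function.
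\end{enumerate}
\end{prop}

\pf Let $M$ be the image of $d\mu(x)\,dt$ by the map $(x,t)\mapsto(x,\xi^u_x(t))$, which is injective on regular parameters. This is a $\sigma$-finite measure on $X\times X$. Let $\check M$ be its image by the exchange of the two factors. We first show that $\check M=M$.

Let $\kappa$ be the density with respect to $M$ of the absolutely continuous part of $\check M$, and let $\kappa_x(t):=\kappa(x,\xi^u_x(t))$. By \eqref{eq:linear}, $f\times f$ multiplies $M$ and $\check M$ by the same constant. Hence $\kappa_{x_1}(a_xt)=\kappa_x(t)$. Now fix a box and parametrize each of its plaques by an unstable curve. The conditional measures of $\mu$ are absolutely continuous and the changes of parameter are affine. Thus, on the set of pairs of points lying on a common plaque, we have
$$M=\int p_y(t_0)\,dt_0\,dt_1\,d\nu(y)$$
for some measure $\nu$ and some finite measurable functions $p_y\geq0$. On that set $\kappa=p_y(t_1)/p_y(t_0)$. Therefore $\kappa_x$ has approximate limit $1$ at $0$ for almost every $x$, and Lemma \ref{lem:zoom} gives $\kappa=1$. This means that $\check M\geq M$. Exchanging the factors, we get $\check M=M$.

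It follows that $\xi^u_x(t)\in X_0$ for almost every $(x,t)$. Lemmas \ref{lem:approx} and \ref{lem:zoom} apply to the function $|e^u(\xi^u_x(t))|/|(\xi^u_x)'(t)|$, which is thus equal to $1$. With Item 4 of Theorem \ref{thm:normal}, this proves the first item. Consequently $|t|$ is a symmetric function of the pair $(x,\xi^u_x(t))$, and the second item follows from $\check M=M$.

For the third item, let $t$ be regular, let $y=\xi^u_x(t)$ and define
$$J_x(t):=\prod_{n\geq1}\frac{|\Jac f(y_{-n})|}{|\Jac f(x_{-n})|}.$$
The gradient of $\Log|\Jac f|$ is bounded by a negative power of $\dist(\cdot,Z)$. By \eqref{eq:intZ} and Item 2 of Theorem \ref{thm:normal}, the product converges locally uniformly to a positive continuous function, and $J_x(0)=1$. Since $\Theta\circ f=|\Jac f|\,\Theta$, Lemma \ref{lem:zoom} applies to $\Theta(y)/(\Theta(x)J_x(t))$. Hence $\Theta\circ\xi^u_x=\Theta(x)J_x$ almost everywhere.\qed

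\section{Estimates on the size of stable curves}\label{sec:size}

\subsection{Area and non regular parameters}

For $0<r\leq1$ and $\varepsilon>0$, let $\mathcal G_{r,\varepsilon}$ be the set of $x\in X_0$ such that
$$\int_{\D(\sqrt r)}|(\xi^s_x)'|^2\,dt\leq\varepsilon$$
and such that every parameter in $\D(r)$ is regular for $\xi^s_x$.

\begin{lemme}\label{lem:good}
For every $\varepsilon>0$, we have $\mu(X\setminus\mathcal G_{r,\varepsilon})=o(r)$ when $r$ tends to $0$.
\end{lemme}

\pf Let $L>0$ and let $g_L$ be equal to $|e^s|^2$ where $|e^s|^2>L$, and to $0$ elsewhere. By Item 1 of Proposition \ref{prop:flat}, the integral above is at most $\pi rL+\int_{\D(\sqrt r)}g_L\circ\xi^s_x\,dt$. If $\pi rL<\varepsilon/2$, Item 2 shows that it exceeds $\varepsilon$ on a set of measure at most $\frac{2\pi r}{\varepsilon}\int g_L\,d\mu$. This measure is $o(r)$, because $|e^s|\in L^2(\mu)$ and $L$ is arbitrary.

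Let us now study the second condition. Let $\phi\leq0$ be a function with $dd^c\phi\geq-\omega$, equal to a positive multiple of $\Log\sum_i\|\sigma_i\|^2$, where the $\sigma_i$ are sections of an ample line bundle with common zero set $Z$. It belongs to $L^1(\mu)$ by \eqref{eq:intZ}. Let $n(x)$ be the number of $t\in\D(2)$ such that $\xi^s_x(t)\in Z$. The positive measure $dd^c(\phi\circ\xi^s_x)+(\xi^s_x)^*\omega$ has an atom at each of these points, of mass bounded below by a positive constant. Testing it against a cut-off function gives
$$n(x)\leq C\int_{\D(3)}\big(|\phi|+|e^s|^2\big)\circ\xi^s_x\,dt .$$
Hence $n\in L^1(\mu)$ by Proposition \ref{prop:flat}. Let $B_r$ be the set of $x$ such that $\xi^s_x(\D(r))$ meets $Z$. The set of $t\in\D$ such that $\xi^s_x(t)\in B_r$ has area at most $\pi r^2n(x)$. Using Proposition \ref{prop:flat} again, we get $\mu(B_r)\leq r^2\int n\,d\mu$.

If $\D(r)$ contains a non regular parameter for $\xi^s_x$, then $x_j\in B_{\alpha^{-j}r}$ for some $j\geq0$, by \eqref{eq:linear}. This happens on a set of measure at most $\sum_j\lambda^{-j}r^2\int n\,d\mu=O(r^2)$.\qed

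\subsection{Stable graphs along an unstable disc}

An \emph{adapted chart} at $x$ is a system of coordinates $(z,w)$, defined near the closure of $\D(3)^2$, in which $\xi^u_x(cz)=(z,0)$ for some $0<c\leq1$. We also require the parameters of $\D(3c)$ to be regular.

\begin{prop}\label{prop:graphs}
For almost every $x$, there exist an adapted chart at $x$ and a measurable function $R:\D\to\,]0,1]$ with the following properties.
\begin{enumerate}
\item For almost every $z\in\D$, there is a holomorphic function $\gamma_z:\D(R(z))\to\D(2)$ with $\gamma_z(0)=z$, whose graph $\{(\gamma_z(w),w)\}$ is an image of regular parameters by $\xi^s_{(z,0)}$. These graphs are pairwise disjoint.
\item The sets $K_R:=\{z\in\D\ ,\ R(z)\geq R\}$ satisfy $\liminf_{R\to0}\frac1R\Leb(\D\setminus K_R)=0$.
\item $\Log R\in L^1(\D)$, and the slope $m(z):=\gamma_z'(0)$ belongs to $L^2(\D)$.
\end{enumerate}
\end{prop}

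\pf Let $\ell_{j,\varepsilon}(x)$ be the area of $\{t\in\D\ ,\ \xi^u_x(t)\notin\mathcal G_{2^{-j},\varepsilon}\}$. By Proposition \ref{prop:flat} and Lemma \ref{lem:good}, its integral is $o(2^{-j})$. Using Fatou's lemma, we get for almost every $x$ and every rational $\varepsilon>0$:
\begin{equation}\label{eq:ell}
\liminf_{j\to+\infty}2^j\ell_{j,\varepsilon}(x)=0\quad\textrm{and}\quad\sum_j\ell_{j,\varepsilon}(x)<+\infty .
\end{equation}
We fix a generic $x$. At a point of $\{w=0\}$, the number $|dw(e^s)|$ is comparable to $\Theta/|e^u|$. By Items 1 and 3 of Proposition \ref{prop:flat}, we can therefore choose the adapted chart and $0<v_0\leq1$ so that $|dw(e^s(z,0))|\geq v_0$ for almost every $z\in\D$. Then $|m|\leq C|e^s|$, and $m\in L^2(\D)$ by Item 2 of the same proposition.

We use the mean value inequality for holomorphic curves \cite[Lemma 4.3.1]{MS}. It provides $\varepsilon_0$ and $C$, depending only on $X$, such that every holomorphic map $\xi:\D(\rho)\to X$ with $\int|\xi'|^2\leq\varepsilon\leq\varepsilon_0$ satisfies $|\xi'|\leq C\sqrt\varepsilon/\rho$ on $\D(\rho/2)$.

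Let $p=(z,0)\in\mathcal G_{r,\varepsilon}$, with $z\in\D$ generic and $r\leq1/16$. The set $\xi^s_p(\D(\sqrt r/2))$ has diameter at most $C\sqrt\varepsilon$. It is contained in $\D(2)\times\D$ if $\varepsilon$ is small with respect to the chart. Let $F:=w\circ\xi^s_p$. Cauchy's estimates give $|F''|\leq C\sqrt\varepsilon/r$ on $\D(\sqrt r/4)$, which contains $\D(r)$. We fix a rational $\varepsilon$ small enough to have
$$|F'-F'(0)|\leq C\sqrt\varepsilon\leq v_0/2\ \textrm{ on }\D(r).$$
Then $F$ is injective on $\D(r)$ and its image contains $\D(v_0r/2)$. This provides a graph $\gamma_z$ over $\D(v_0r/2)$, made of regular parameters.

We set $R(z):=v_02^{-j-1}$, where $j\geq4$ is the first integer such that $(z,0)\in\mathcal G_{2^{-j},\varepsilon}$. The area of $\{R(z)<v_02^{-j-1}\}$ is at most $c^{-2}\ell_{j,\varepsilon}(x)$. Hence \eqref{eq:ell} gives the second item and the integrability of $\Log R$. Finally, if two graphs meet, they coincide near their common point by Item 4 of Theorem \ref{thm:normal}. They then coincide at $w=0$, so they correspond to the same $z$.\qed

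\section{Holomorphy of the stable jets}\label{sec:jets}

For $p\in X_0$ and $k\geq1$, let $j^k(p)$ be the $k$-jet at $p$ of the stable curve of $p$, seen as a non parametrized germ of smooth curve. It is a point of the complex manifold of $k$-jets of smooth curves in $X$. In an adapted chart, $j^k(z,0)$ is given by the first $k$ derivatives of $\gamma_z$ at $0$.

\begin{prop}\label{prop:jets}
For every $k\geq1$ and almost every $x$, the map $j^k\circ\xi^u_x$ coincides almost everywhere with a holomorphic map defined on the set of regular parameters.
\end{prop}

It suffices to prove this on a disc $\D(\varrho(x))$ with $\varrho(x)>0$. Indeed, by recurrence, $\varrho(x_{-n})$ is bounded below along a subsequence. The map $f^n$ sends stable jets to stable jets, it is a local biholomorphism at the points which correspond to regular parameters, and it dilates the unstable parameter by $\alpha^n$. We proceed by induction on $k$.

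\subsection{The stable direction}\label{sec:k1}

We prove that the function $m$ of Proposition \ref{prop:graphs} is holomorphic. We discard from $K_R$ the null set on which $\gamma_z$ is not defined. The formulas $\phi_w(z):=\gamma_z(w)$ for $z\in K_R$ and $\phi_w(z):=z$ for $|z|\geq2$ define a holomorphic motion over $\D(R)$. We extend it by Theorem \ref{thm:motion} and denote by $V_R$ its speed. Since $\phi_w$ preserves $\D(2)$, we have
\begin{equation}\label{eq:VR}
V_R=m\ \textrm{ on }K_R\ ,\qquad|V_R|\leq2/R\ \textrm{ on }\D\ ,\qquad|\bar\partial V_R|\leq1/R .
\end{equation}
In particular $m$ is approximately differentiable almost everywhere, and its approximate differential is the differential of $V_R$ almost everywhere on $K_R$.

By Lemma \ref{lem:approx}, the map $E^s\circ\xi^u_x$ is thus approximately differentiable at $0$ for almost every $x$. It is a section of the holomorphic bundle $(\xi^u_x)^*\mathbb P(TX)$. The antilinear part of its differential is an intrinsic tensor
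$$\mathcal B(x):\overline{E^u(x)}\otimes E^s(x)\longrightarrow T_xX/E^s(x)\simeq E^u(x),$$
which is measurable and invariant by $f$. Let $|\mathcal B|$ be its norm in the frame $(e^u,e^s)$. The invariance gives $|\bar a_xb_x|\,|\mathcal B(x_1)|=|a_x|\,|\mathcal B(x)|$, that is $|\mathcal B|\circ f=\alpha|\mathcal B|$. Poincar\'e's recurrence theorem forces $\mathcal B=0$ almost everywhere.

By Proposition \ref{prop:flat}, for almost every $x$ we obtain $\bar\partial V_R=0$ almost everywhere on $K_R$. Let $\varphi$ be a test function on $\D$. Using \eqref{eq:VR}, we get
$$\Big|\int_\D m\,\bar\partial\varphi\Big|\leq\Big|\int_\D\varphi\,\bar\partial V_R\Big|+\int_{\D\setminus K_R}|m-V_R|\,|\bar\partial\varphi|\leq\|\varphi\|_{C^1}\Big(\frac3R\Leb(\D\setminus K_R)+\int_{\D\setminus K_R}|m|\Big).$$
By Items 2 and 3 of Proposition \ref{prop:graphs}, the right hand side tends to $0$ along a sequence of values of $R$. Hence $m$ coincides almost everywhere with a holomorphic function on $\D$. This proves Proposition \ref{prop:jets} for $k=1$.

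\subsection{The higher jets}

We assume Proposition \ref{prop:jets} for some $k\geq1$ and prove it for $k+1$. We fix $\epsilon:=1/100$. The sub-mean value inequality for $\Log|g|$ implies the following two constants estimate.
\begin{itemize}
\item[$(\ast\ast)$] Let $g$ be holomorphic on $\D(\rho)$ with $|g|\leq B$. If $|g|\leq b\leq B$ outside a set of area at most $\epsilon\pi\rho^2/4$, then $|g|\leq b^{1-\epsilon}B^\epsilon$ on $\D(\rho/2)$.
\end{itemize}

{\bf 1) Choice of nearby unstable discs.}

By Lusin's theorem, there are compact sets $L\subset X_0$ of measure arbitrarily close to $1$, and $r_0>0$, with the following properties. The points $p\in L$ are generic for the previous statements, and the parameters of $\D(r_0)$ are regular for $\xi^u_p$. Moreover $\xi^u_p$ and the holomorphic representative of $j^k\circ\xi^u_p$ on $\D(r_0)$ depend continuously on $p\in L$. By Lemma \ref{lem:approx} for stable curves, we may assume that $x\in L$ and that $0$ is a density point of $(\xi^s_x)^{-1}(L)$.

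Let $\tau_n:=2^{-n}$. For $n$ large we choose $y_n=\xi^s_x(t_n)\in L$ with $\tau_n/2\leq|t_n|\leq\tau_n$. We work in the adapted chart of Proposition \ref{prop:graphs}. The unstable curve of $y_n$ contains a graph $\{w=\eta_n(z)\}$ through $y_n$, over a disc centered at $0$ and independent of $n$, and $\eta_n$ tends uniformly to $0$. We have $|w(y_n)|\asymp\tau_n$. Item 4 of Theorem \ref{thm:normal} then shows that $\eta_n$ does not vanish. Harnack's inequality for $-\Log|\eta_n|$ provides $\delta>0$ such that, for $n$ large,
\begin{equation}\label{eq:harnack}
\tau_n^{1+\epsilon}\leq|\eta_n|\leq\tau_n^{1-\epsilon}\quad\textrm{and}\quad|\eta_n'/\eta_n|=O(n)\quad\textrm{on }\D(2\delta).
\end{equation}
Let $H(p)$ be the $k$-th derivative at $p$ of the stable curve of $p$, written as a graph over the $w$-axis. By the induction hypothesis and the choice of $L$, up to reducing $\delta$, there exist holomorphic functions $H_n$ and $H_\infty$ on $\D(2\delta)$ such that
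$$H_n(z)=H(z,\eta_n(z))\quad\textrm{and}\quad H_\infty(z)=H(z,0)=\gamma_z^{(k)}(0)\quad\textrm{almost everywhere,}$$
and $H_n$ tends uniformly to $H_\infty$.\\

{\bf 2) Comparison along the stable graphs.}

Let $R>0$ and $z\in K_R\cap\D(\delta)$. For $n$ large, uniformly in $z$, and for $|\zeta|<2$, Rouch\'e's theorem shows that the graph of $\gamma_z$ meets $\{w=\zeta\eta_n\}$ at a single point close to $(z,0)$. The graphs being disjoint, the first coordinate of this point defines a holomorphic motion of $K_R\cap\D(\delta)$ with parameter $\zeta$. Let $(z_n,w_n)$ be the point obtained for $\zeta=1$. By Theorem \ref{thm:motion}, the preimage of a null set by $z\mapsto z_n$ is a null set. Hence, for almost every $z$, the point $(z_n,w_n)$ belongs to $X_0$ and $H_n(z_n)=H(z_n,w_n)=\gamma_z^{(k)}(w_n)$. Taylor's formula and \eqref{eq:harnack} give
\begin{equation}\label{eq:taylor1}
z_n-z=m(z)w_n+O(w_n^2)\ ,\qquad w_n=\eta_n(z)\big(1+O(n\tau_n^{1-\epsilon})\big),
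\end{equation}
\begin{equation}\label{eq:taylor2}
H_n(z_n)=H_\infty(z)+\gamma_z^{(k+1)}(0)\,w_n+O(w_n^2).
\end{equation}
The constants depend on $R$, but not on $z$ or $n$.

We choose $R_0$ such that $\Leb(\D(\delta)\setminus K_{R_0})\leq\epsilon\pi\delta^2/64$. The functions $H_n$ being uniformly bounded, \eqref{eq:taylor1} and \eqref{eq:taylor2} imply $H_n-H_\infty=O(\tau_n^{1-\epsilon})$ almost everywhere on $K_{R_0}\cap\D(\delta)$. From $(\ast\ast)$ we deduce
\begin{equation}\label{eq:close}
H_n-H_\infty=O(\tau_n^{1-2\epsilon})\ \textrm{ on }\D(\delta/2).
\end{equation}

{\bf 3) Conclusion.}

Let $Q_n:=(H_n-H_\infty)/\eta_n$. This function is holomorphic, and $Q_n=O(\tau_n^{-3\epsilon})$ on $\D(\delta/2)$ by \eqref{eq:harnack} and \eqref{eq:close}. Let $R>0$ be arbitrary and let $z\in K_R\cap\D(\delta/4)$ be generic. By \eqref{eq:close} and Cauchy's estimates,
$$H_n(z_n)-H_n(z)=H_\infty'(z)\,m(z)\,w_n+O(\tau_n^{1-2\epsilon}|w_n|).$$
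We subtract this from \eqref{eq:taylor2}, divide by $\eta_n(z)$ and use \eqref{eq:taylor1}. We obtain
\begin{equation}\label{eq:Qn}
Q_n(z)=\gamma_z^{(k+1)}(0)-m(z)H_\infty'(z)+O(\tau_n^{1-2\epsilon}).
\end{equation}
Taking $R=R_0$ and applying $(\ast\ast)$ on $\D(\delta/4)$, we get $Q_{n+1}-Q_n=O(\tau_n^{1/2})$ on $\D(\delta/8)$. Hence $Q_n$ converges on that disc to a holomorphic function $Q$. Since \eqref{eq:Qn} holds for every $R$, we have $\gamma_z^{(k+1)}(0)=Q(z)+m(z)H_\infty'(z)$ for almost every $z\in\D(\delta/8)$. The right hand side is holomorphic by Section \ref{sec:k1}. This completes the proof of Proposition \ref{prop:jets}.\qed

\subsection{Application: two local holomorphic foliations}

\begin{lemme}\label{lem:cover}
Let $P\subset X$ be a holomorphic disc, embedded up to its boundary. Let $\xi:\C\to X$ be a non constant holomorphic map sending a neighborhood of $0$ into $P$. Then there is a domain $\Omega\ni0$ such that $\xi(\Omega)$ is a subset of $P$ of full area.
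\end{lemme}

\pf Let $\Omega$ be the component of $0$ in the interior of $\xi^{-1}(P)$. By Liouville's theorem $\Omega\neq\C$, and by the identity theorem $\xi(\partial\Omega)\subset\partial P$. Assume that $\xi(\Omega)$ avoids a compact set $L\subset P$ of positive area. Let $h$ be the harmonic measure of $L$ in the component of $P\setminus L$ adjacent to $\partial P$. The function $h\circ\xi$, extended by $0$ outside $\Omega$, is subharmonic, bounded and non constant on $\C$. This is impossible.\qed

\begin{prop}\label{prop:foliations}
There exists an open set $U\subset X$ with coordinates $(u,s)\in\D^2$, on which $\mu$ is equivalent to $\vol$, such that $E^u=\C\,\partial_u$ and $E^s=\C\,\partial_s$ almost everywhere on $U$.
\end{prop}

\pf Let $x$ be generic and let us use the chart of Proposition \ref{prop:graphs}. By Proposition \ref{prop:jets} and the holomorphy of $m$ on $\D$, each coefficient $\gamma_z^{(k)}(0)/k!$ coincides almost everywhere on $\D$ with a holomorphic function $c_k(z)$. Cauchy's estimates give $|c_k(z)|\leq2R(z)^{-k}$ almost everywhere. The sub-mean value inequality yields
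$$\forall z\in\D(1/2)\ ,\quad\Log|c_k(z)|\leq\Log2+\frac{4k}\pi\int_\D|\Log R| .$$
The integral is finite by Proposition \ref{prop:graphs}. Hence $\gamma(z,w):=z+\sum_{k\geq1}c_k(z)w^k$ is holomorphic near $(0,0)$. The graphs of the functions $\gamma(z,\cdot)$ are the plaques of a holomorphic foliation $\mathcal F^s$ near $x$.

For almost every $z$, the plaque through $(z,0)$ coincides near that point with the stable curve of $(z,0)$. By Lemma \ref{lem:cover}, this curve covers almost all of the plaque. We apply Proposition \ref{prop:flat} along $\xi^u_x$, and then along the stable curves. We find that almost every point of almost every plaque belongs to $X_0\cap\{\psi>0\}$, and that $E^s$ is tangent to the plaque there. By Fubini's theorem, $\mu$ is equivalent to $\vol$ near $x$ and $E^s=T\mathcal F^s$ almost everywhere near $x$.

The same argument for $f^{-1}$ provides a holomorphic foliation $\mathcal F^u$ near $x$, tangent to $E^u$ almost everywhere. The two foliations are transverse at some point, near which we take product coordinates.\qed

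\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The inequality $\chi_1\leq\frac12\Log\lambda$ is part of Proposition \ref{prop:norm}. Together with \eqref{eq:ruelle}, it shows that the first item of Theorem \ref{thm:main} implies the second one. We now prove that the second item implies the third one. The remaining implication is checked in Section \ref{sec:examples}.

\subsection{Flat charts}

A \emph{flat chart} is a local biholomorphism $\varphi$ from an open subset of $\C^2$ to $X$ such that, almost everywhere, $\psi\circ\varphi>0$ and $\varphi_*\partial_u$, $\varphi_*\partial_s$ are equal to $e^u$, $e^s$ up to factors of modulus $1$. A \emph{rigid motion} is an affine map of $\C^2$ whose linear part is diagonal and unitary.

A holomorphic function of constant modulus is constant. Hence the local transitions between flat charts are rigid motions. For the same reason, wherever $f^n$ is a local biholomorphism, it reads in flat charts as an affine map whose linear part is diagonal, with entries of moduli $\alpha^n$ and $\alpha^{-n}$. Conversely, if $\varphi$ is flat and $B$ is the inverse of such an affine map, then $f^n\circ\varphi\circ B$ is flat outside an analytic subset.

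\begin{lemme}\label{lem:chart}
There exists a flat chart defined on a bidisc.
\end{lemme}

\pf Let $U$ be given by Proposition \ref{prop:foliations}, slightly reduced, and let us write $e^u=\beta\,\partial_u$ on $U$. We claim that $|\beta|$ does not depend on $s$, up to a null set. We choose a compact set $L\subset U$ of positive measure on which $\Log|\beta|$ is continuous, and an open set $U'\supset L$ with $\mu(U')<2\mu(L)$.

Let $p,p'$ be generic points of a generic vertical plaque. By Proposition \ref{prop:flat}, $\xi^s_p$ is tangent to $\partial_s$ near $0$. By Lemma \ref{lem:cover}, $p$ and $p'$ are joined in the plaque by a path $\sigma$ which is the image of a path of regular parameters. Each $f^n$, $n\geq0$, is a local biholomorphism along $\sigma$, and the diameter of $f^n(\sigma)$ tends to $0$.

By Birkhoff's theorem, the sets $\{n,\ p_n\in L\}$ and $\{n,\ p'_n\in L\}$ have density $\mu(L)$. Up to finitely many integers, both are contained in $\{n,\ p_n\in U'\}$, whose density is less than $2\mu(L)$. They thus have infinitely many common elements. For such a large $n$, we have $f^n(\sigma)\subset U$. Since $f^n$ preserves $E^s$, we have $\partial_s(u\circ f^n)=0$ near $\sigma$, so that $\partial_u(u\circ f^n)$ is constant along $\sigma$. Proposition \ref{prop:norm} then gives
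$$|\beta(p)|\,/\,|\beta(p')|=|\beta(p_n)|\,/\,|\beta(p'_n)| .$$
The right hand side tends to $1$ along these integers, which proves the claim.

The same holds for $e^s$, with the variables exchanged. Near a generic point $p\in U$, we replace $u$ and $s$ by the parameters of $\xi^u_p$ and $\xi^s_p$ on the two plaques through $p$. By Item 1 of Proposition \ref{prop:flat} and the claim, the new coordinates define a flat chart.\qed

\subsection{Extension to \texorpdfstring{$\C^2$}{C2}}

We use the meromorphic version of Hartogs' theorem, due to Rothstein \cite{Ro}, in the form given by Shiffman \cite{Sh}. Let $g$ be holomorphic on a bidisc $\Delta^2$. If $g(\cdot,s)$ extends meromorphically to $\C$ for almost every $s\in\Delta$, then $g$ extends meromorphically to $\C\times\Delta$.

\begin{lemme}\label{lem:global}
There exists a meromorphic map $\Phi:\C^2\dashrightarrow X$ which is a flat chart on an open set of full measure.
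\end{lemme}

\pf Let $\varphi$ be a flat chart on $\Delta^2$, with $\Delta=\D(\varrho)$. We may assume that it takes its values in an affine chart of a projective embedding of $X$. By Proposition \ref{prop:flat}, for almost every $(u,s)$ and for $t$ small, we have $\xi^u_{\varphi(u,s)}(t)=\varphi(u+e^{i\theta}t,s)$ for some real $\theta$. Hence $\varphi(\cdot,s)$ extends to $\C$ for almost every $s$. The theorem above, applied to the coordinates of $\varphi$, extends $\varphi$ meromorphically to $\C\times\Delta$.

Let $\Delta':=\D(\varrho/2)$. For almost every $p=(u_p,s_p)\in\Delta'^2$, there are infinitely many $n$ such that $f^{-n}(\varphi(p))\in\varphi(\Delta'^2)$. For these integers we have near $p$
\begin{equation}\label{eq:functional}
f^{-n}\circ\varphi=\varphi\circ B_n ,
\end{equation}
where $B_n$ is affine, $B_n(p)\in\Delta'^2$, and the linear part of $B_n$ is diagonal with entries of moduli $\alpha^{-n}$ and $\alpha^n$. By the identity theorem, \eqref{eq:functional} holds on the convex set $(\C\times\Delta)\cap B_n^{-1}(\C\times\Delta)$.

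We first use it as $\varphi=f^n\circ\varphi\circ B_n$. It shows that $\varphi$ is flat outside an analytic subset of $(\C\times\Delta)\cap B_n^{-1}(\Delta^2)$. This open set contains $\{|u-u_p|<\alpha^n\varrho/2\}\times\{s_p\}$. Varying $p$ and $n$, we see that $\varphi$ is flat on an open subset of full measure of $\C\times\Delta'$.

We now fix a generic $p\in\D(\varrho/4)^2$. The map $f^{-n}\circ\varphi\circ B_n^{-1}$ is meromorphic on $B_n(\C\times\Delta')$, it is flat on an open subset of full measure, and it coincides with $\varphi$ near $B_n(p)$. Its domain contains $\C\times\D(\alpha^n\varrho/4-\varrho)$. For $n$ large these maps extend $\varphi$, and they glue to the desired map $\Phi$.\qed

\subsection{Construction of the torus}

Let $\mathcal V$ be the largest open set on which $\Phi$ is a flat chart. Let $\Gamma$ be the group of rigid motions $g$ such that $\Phi\circ g=\Phi$. It preserves $\mathcal V$, and it is discrete since $\Phi$ is injective on some open set. If $p,p'\in\mathcal V$ have the same image, the local transition from $p$ to $p'$ is a rigid motion, which belongs to $\Gamma$ by the identity theorem. Hence the fibers of $\Phi|_{\mathcal V}$ are the orbits of $\Gamma$.

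By \eqref{eq:theta}, $\Phi^*\mu$ is a positive constant multiple of the Lebesgue measure on $\mathcal V$. Since $\mu$ is finite, $\C^2/\Gamma$ has finite volume. A discrete group of euclidean isometries of finite covolume is cocompact, and its translations form a lattice $\Lambda$ of finite index, by Bieberbach's theorems \cite[Chapter 3]{Wo}.

Let $\mathbb T:=\C^2/\Lambda$ and $G:=\Gamma/\Lambda$. The map $\Phi$ induces a dominant meromorphic map $\pi:\mathbb T\dashrightarrow X$. The torus $\mathbb T$ has algebraic dimension $2$, so it is an abelian surface and $\pi$ is rational. Since $\mathcal V$ has full measure, almost every fiber of $\pi$ is an orbit of $G$. Hence $\mathbb T/G\dashrightarrow X$ is birational, and $\mu$ is the image of the Haar measure.

Finally, we choose generic points $p,p'\in\mathcal V$ with $\Phi(p')=f(\Phi(p))$. Near $p$ we have $f\circ\Phi=\Phi\circ A$, where $A$ is affine with diagonal linear part, and this relation extends to $\C^2$. For $g\in\Gamma$, the maps $AgA^{-1}$ and $A^{-1}gA$ are rigid motions. They preserve $\Phi$, because $f$ is birational. Hence $A$ normalizes $\Gamma$ and $\Lambda$. It induces an automorphism of $\mathbb T$ which normalizes $G$ and satisfies $f\circ\pi=\pi\circ A$. This is the third item of Theorem \ref{thm:main}.\qed

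\section{Kummer examples and Cremona transformations}\label{sec:examples}

Let $f$ be a Kummer example with $\lambda>1$. The eigenvalues $a,b$ of the linear part of $A$ satisfy $|ab|=1$, and we assume $|a|\geq|b|$. Dynamical degrees are invariant under generically finite semi-conjugacies, hence $\lambda=|a|^2$. The Haar measure is ergodic for $A$, with exponents $\pm\Log|a|$ and entropy $2\Log|a|$.

Since $\pi$ is generically finite, the image of the Haar measure is absolutely continuous and has the same exponents and the same entropy. It satisfies \eqref{eq:int}, because $\Log\dist(\pi(\cdot),I)$ has only logarithmic singularities along an algebraic subset of $\mathbb T$. Hence the third item of Theorem \ref{thm:main} implies the first two, and the proof of that theorem is complete.\\

\noindent\underline{\textbf{Proof of Corollary \ref{cor:main}:}} The measure $\mu_f$ is ergodic, satisfies \eqref{eq:int} and has entropy $\Log\lambda$, by \cite{BD,Duj}. It gives no mass to algebraic curves, so its absolutely continuous part is invariant. If $\mu_f$ is not singular, it is therefore absolutely continuous by ergodicity, and $f$ is a Kummer example by Theorem \ref{thm:main}.

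A Kummer example is birationally conjugate to an automorphism of the minimal resolution of $\mathbb T/G$. Its dynamical degree $a\bar a$ is an eigenvalue of the action of $A$ on the lattice $H^2(\mathbb T,\mathbb Z)$, hence it is an algebraic unit. For an algebraically stable map of $\mathbb P^2$, $\lambda$ is the degree of $f$. This is an integer larger than $1$, which is not a unit.\qed\\

Kummer examples do occur among Cremona transformations. If $E=\C/\mathbb Z[i]$, the quotient of $E\times E$ by the multiplication by $i$ is a rational surface, on which $\mathrm{GL}_2(\mathbb Z[i])$ acts, see \cite{CD}. The elements of spectral radius larger than $1$ give birational maps of $\mathbb P^2$ with an absolutely continuous measure of maximal entropy. By the proof above, these maps are never algebraically stable on $\mathbb P^2$.

\end{document}
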